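\documentclass[10pt]{article}

\usepackage{amsmath,amsfonts,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Clairvoyant Demon Succeeds on Six Vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Winkler's \emph{clairvoyant demon problem} asks for which graphs two
independent random walks, both known in advance, can with positive
probability be scheduled so that they never collide. The demon fails on
$K_3$, is conjectured to succeed on $K_n$ for $n\geq4$, and is known by
multiscale arguments to succeed when $n$ is sufficiently large. We prove
that it succeeds on $K_n$ for every $n\geq 6$, with probability at least
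$0.84$ from distinct starting vertices. The proof uses neither
renormalization nor a computer. It compares horizontal with vertical gaps
in the set of reachable positions. We deduce that almost every walk on
these graphs is evasive, and that the demon succeeds on the icosahedron
and on every cube of dimension at least seven.
\end{abstract}

\section{Introduction}

The clairvoyant demon goes back to a 1993 paper of Coppersmith, Tetali,
and Winkler \cite{CTW} on token passing in distributed systems. Two tokens
perform independent simple random walks on a finite connected graph $G$,
and at each tick a scheduler decides which of them takes its next step.
A scheduler who cannot see the future can put off a collision only for
polynomial expected time. Winkler asked what happens if the scheduler is
shown both walks in full beforehand.

\begin{dfn}
A pair $(R,S)$ of infinite walks on $G$ is \emph{successful} if their
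steps can be interleaved so that the tokens never share a vertex. The
\emph{clairvoyant demon succeeds on $G$} if two independent random walks
on $G$ form a successful pair with positive probability.
\end{dfn}

The demon fails on paths and cycles \cite{W}, and in particular on $K_3$.
Winkler conjectured that it succeeds on $K_4$, and simulations suggest
success on $K_n$ for all $n\geq4$; see \cite{G2,Gr}. If tokens may also
retrace their steps, the threshold is exactly $n=4$, by results of Winkler
\cite{W} and of Balister, Bollob\'as, and Stacey \cite{BBS}. The original
problem is of a different nature: G\'acs \cite{G1} showed that if the
demon succeeds, then the chance of first being blocked at a large distance
decays only polynomially. This rules out the usual contour counting.

Abrams, H.~Landau, Z.~Landau, Pommersheim, and Zaslow \cite{ALLPZ}
approached the problem through \emph{evasive} walks, those which form a
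successful pair with a random walk with positive probability. They
determined which graphs carry evasive walks, but the families they
constructed have measure zero. Positive measure was first obtained by
G\'acs \cite{G2}, who proved that the demon succeeds on $K_n$ for all
sufficiently large $n$. Basu, Sidoravicius, and Sly \cite{BSS} gave a
second proof. Both proofs are long multiscale inductions that need $n$ to
be enormous in order to start.

We prove the following.

\begin{thm}\label{main}
The clairvoyant demon succeeds on $K_n$ for every $n\geq6$. More
precisely, let $q_n$ be the probability that independent random walks
started at distinct vertices of $K_n$ do not form a successful pair. Then
$q_n\leq0.16$ for all $n\geq6$, and $q_n=(1+O(1/n))/n^2$.
\end{thm}

\noindent This settles the problem for every complete graph except $K_4$
and $K_5$. Our argument does not reach those two, so Winkler's conjecture
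for $K_4$ remains open.

Here is the idea. Mark the reachable positions in a large box, and
consider a vertical run of $\ell$ unreachable ones. In each of its rows,
the nearest reachable position on the left makes an attempt to cross the
horizontal gap. We give each horizontal gap a \emph{cost}, which measures
how many rows it takes to cross and averages $\mu$ per letter. The same
rule gives the vertical run a cost of about $\mu\ell$. Hence at most about
$\mu\ell$ of its rows see a horizontal gap that is cheaper than the
vertical one. By symmetry, half of all unreachable positions are of this
kind. So if $\mu<1/2$, long runs must be rare. Conversely, if unreachable
positions are rare then $\mu$ is small, and a continuity argument joins
the two implications.

Section \ref{sec.gaps} sets up the gaps and counts the shortest ones.
Section \ref{sec.cost} defines the cost and bounds $\mu$. In Section
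\ref{sec.success} we compare the two directions and prove Theorem
\ref{main}. Section \ref{sec.variants} treats evasive walks and some
other graphs.

\section{Gaps in a random box}\label{sec.gaps}

From now on $n\geq6$, and
$$m=n-1,\qquad \tau=\frac m{m-1}.$$
The vertices of $K_n$ are \emph{letters}, and a \emph{word} is a finite
walk $x=x_0x_1\cdots x_h$ with $h\geq1$. We write $k(x)$ for the number of
distinct letters in $x$, and $e(x)=(n-k(x))/m$. Thus $e(x)$ is the chance
that a step from a letter of $x$ lands on a letter not in $x$.

Let $R_0,R_1,\ldots$ and $S_0,S_1,\ldots$ be independent random walks with
uniform initial letters. The tokens start at $R_1$ and $S_1$; the terms
with index $0$ are only a convenience. We use the percolation picture,
attributed in \cite{BSS} to Alon. The site $(i,j)$ is \emph{open} if
$R_i\neq S_j$ and \emph{closed} otherwise. An \emph{open path} moves
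through open sites by unit steps to the right or upward. The
\emph{cluster} of a site is the set of sites on open paths starting there.
Almost surely every row and column has infinitely many closed sites, so an
infinite open path moves both tokens infinitely often. By K\"onig's lemma,
$q_n$ is therefore the probability that $(1,1)$ has a finite cluster,
given that it is open.

Fix $t\in(0,1)$ and put $\eps=1-t$. A random integer $N\geq1$ is
\emph{geometric} if $\Pr(N\geq i)=t^{i-1}$. Let $A$ and $B$ be geometric,
independent of each other and of the walks. \emph{The box} is
$[1,A]\times[1,B]$.

\begin{dfn}
The sites of row $0$ and column $0$ are \emph{live}. A site of the box is
\emph{live} if it is open and its left or lower neighbor is live, and
\emph{dead} otherwise. A \emph{vertical gap} is a maximal run of dead
sites in a column of the box, and a \emph{horizontal gap} is such a run in
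a row. For a dead site $z=(w,j)$, let $H=H(z)$ and $V=V(z)$ be the
distances to the nearest live sites directly to its left and directly
below it, and put
$$x(z)=R_{w-H}\cdots R_w,\qquad y(z)=S_{j-V}\cdots S_j.$$
\end{dfn}

The first site of a gap is closed. Hence $S_j$ occurs in $x(z)$, and $R_w$
occurs in $y(z)$.

For a random function $f$ on dead sites and a condition $C$, write
$$[f;C]=\eps^2\,\E\sum_z f(z),\qquad [C]=[1;C],$$
where $z$ runs over the dead sites of the box satisfying $C$. Since
$\Pr((A,B)=z)$ equals $\eps^2$ times the probability that $z$ is in the
box, a quantity such as $[V=1]$ is just the probability that the corner
$(A,B)$ is dead with $V=1$. Exchanging $(R,A)$ with $(S,B)$ preserves the
measure and exchanges $(H,x)$ with $(V,y)$. We call this symmetry
\emph{transposition}.

Say that $(1,1)$ \emph{fails} if its cluster reaches neither column $A$
nor row $B$, and put
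\begin{align*}
\eta&=\Pr\big((1,1)\text{ fails}\mid (1,1)\text{ is open}\big),\\
\beta&=\Pr\big((1,1)\text{ fails}\mid A\geq2,\ (1,1)\text{ and }(2,1)
\text{ are open}\big).
\end{align*}
By the symmetry of $K_n$, specifying the letters at these sites does not
change $\eta$ or $\beta$. Each is the expectation of a random power of $t$
on the event that the cluster is finite. So both are continuous in $t$,
and $\eta\to q_n$ as $t\to1$. Rotating the box through half a turn shows
that $\eta$ is also the probability that $(A,B)$ is dead, given that it is
open. Our goal is to prove that $\beta<1/8$ for every $t$.

\begin{rem}\label{lowest}
If a cluster reaches a column $i$ to the right of its starting point, then
its lowest site $(i,j)$ in that column is entered from $(i-1,j)$. The row
$j$ is a stopping time for $S$ which does not depend on
$R_{i+1},R_{i+2},\ldots$. So the cluster starts afresh there from two
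adjacent open sites.
\end{rem}

\begin{lem}\label{pair}
Condition on $R$ and on $S_0,\ldots,S_j$, and suppose that $(i-1,j)$ and
$(i,j)$ are open. Then the cluster of $(i-1,j)$ reaches column $i+1$ with
probability at least $23/24$, and it surely does so unless $R_{i+1}=S_j$.
Consequently $\beta\leq t/(120\eps)$.
\end{lem}

\begin{proof}
Suppose $R_{i+1}=S_j$. The cluster reaches column $i+1$ in row $j+1$
unless $S_{j+1}=R_i$. In that case it contains $(i-1,j+1)$, and it reaches
column $i+1$ in row $j+2$ unless $S_{j+2}$ is $R_{i-1}$ or $R_{i+1}$. The
second possibility restores the initial situation. So the probability $p$
of never reaching column $i+1$ satisfies $p\leq(1+p)/m^2$, whence
$p\leq1/(m^2-1)\leq1/24$.

Now condition as in the definition of $\beta$. By Remark \ref{lowest}, the
last column of the cluster is a given $i\geq2$ with probability at most
$1/(24m)\leq1/120$. Failure then requires $A>i$, which has probability
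$t^{i-1}$. Summing over $i$ gives the bound.
\end{proof}

\begin{lem}\label{counts}
Put $P=[V=1]$ and $U=[V\geq2]$. Then
\begin{gather}
\eta=\frac{m-1}m\,t\beta+\frac{1+(m-1)\beta}{m^2}\,t^2,\label{eta}\\
P=\frac{1-t\eta}n,\qquad U=\frac{(m+t)\eta}n,\label{PU}\\
[\,\eps+t\,e(y)\,;V\geq2]\leq \frac{tP}m.\label{budget}
\end{gather}
\end{lem}

\begin{proof}
Let $(1,1)$ be open. Failure requires $A\geq2$. If $(2,1)$ is open, it
then has probability $\beta$. If $(2,1)$ is closed, it also requires
$B\geq2$. In that case either $(1,2)$ is closed, which has probability
$1/m$, or both $(1,2)$ and $(2,2)$ are open. This gives \eqref{eta}.

The corner $(A,B)$ is dead with $V=1$ exactly when it is closed and its
lower neighbor is live. Separating $B=1$ from $B\geq2$, we get
$P=\eps/n+t\cdot\frac mn(1-\eta)\cdot\frac1m$. The corner is dead with
probability $P+U=(1+m\eta)/n$, and \eqref{PU} follows.

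Finally, a dead site $z=(w,j)$ is the last site of its horizontal gap if
$A=w$. It is also last if $A>w$ and $R_{w+1}$ does not occur in $y(z)$,
for then $(w+1,j-V),\ldots,(w+1,j)$ are all live. Given $S$, $B$,
$R_0,\ldots,R_w$ and $A\geq w$, these two events have total probability
$\eps+t\,e(y(z))$. Each horizontal gap has one first and one last site, so
$[\eps+t\,e(y);V\geq1]\leq[H=1]=P$. The sites with $V=1$ contribute
$(1-t/m)P$ to the left side, which leaves \eqref{budget}.
\end{proof}

\section{The cost of a word}\label{sec.cost}

Let $x=x_0\cdots x_h$ be a word, $1\leq c\leq h$, and $b$ a letter. Form
an array whose columns $c,\ldots,h$ carry the letters $x_c,\ldots,x_h$,
and whose rows, geometric in number, carry a random walk started at $b$.
Let $\theta_c(b)$ be the probability that an open path leads from the
bottom left site to the last column or the top row. For
$0\leq i<c\leq h$ put
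$$\alpha_{i,c}=\frac1m\sum_{b\notin\{x_i,\ldots,x_c\}}\theta_c(b).$$
Think of a live site in column $i$ whose right neighbor is closed. Then
$\alpha_{i,c}$ is the chance that in the next row it spreads as far as
column $c$, and that an open path continues from there to the last column
or the top.

We have $\theta_c(b)\geq\eps$ and $\theta_c(b)\geq\theta_{c+1}(b)$ when
$b\neq x_c$. So $\alpha_{i,c}$ is nonincreasing in $c$ and nondecreasing
in $i$, and $\eps/\tau\leq\alpha_{i,i+1}\leq1/\tau$.

\begin{dfn}
The \emph{weights} $v_1,\ldots,v_h$ of $x$ are the solution of the
triangular system
\begin{equation}\label{weights}
\sum_{c=i+1}^h\alpha_{i,c}v_c=1\qquad(0\leq i<h).
\end{equation}
The \emph{cost} of $x$ is $g(x)=v_1+\cdots+v_h$.
\end{dfn}

Here $v_h=\tau$, and $v_c$ depends only on $x_{c-1}\cdots x_h$. Backward
induction, using the monotonicity in $i$, gives $0\leq v_c\leq\tau/\eps$.

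\begin{lem}\label{compare}
If $\sum_{c>i}\alpha_{i,c}u_c\geq a$ for all $0\leq i<h$, then
$u_1+\cdots+u_h\geq a\,g(x)$.
\end{lem}

\begin{proof}
Run a Markov chain from $0$ to $h$ which from state $i$ jumps to a state
$\geq c$ with probability $\alpha_{i,c}$, for each $c>i$, and otherwise
stays put. Let $N_i$ be the expected time it spends at $i$. It passes from
below $c$ to $c$ or beyond exactly once, so
$\sum_{i<c}N_i\alpha_{i,c}=1$. Therefore
$\sum_cu_c=\sum_iN_i\sum_{c>i}\alpha_{i,c}u_c$. Taking $u=v$ gives
$g(x)=\sum_iN_i$, and the lemma follows.
\end{proof}

\subsection{Extensions}

Appending a letter to a word can change all of its weights. We anticipate
this by averaging over the future.

\begin{dfn}
The \emph{random extension} $x'$ of $x=x_0\cdots x_h$ is obtained by
continuing $x$ for $N-1$ random steps, where $N$ is geometric. Writing
$v'_c$ for its weights, put
$$\hat g(x)=\tau+\E(v'_1+\cdots+v'_{h-1}).$$
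Let $\mu$ be the expected first weight of the random extension of a random
walk $x_0x_1x_2$.
\end{dfn}

\begin{lem}\label{extend}
Let $x=x_0\cdots x_h$ be a word, and let $b$ range over the letters other
than $x_h$.
\begin{enumerate}
\item[(a)] $g(xb)\geq g(x)$, and $g(xb)\geq\tau g(x)$ if $b$ does not
occur in $x$. Hence $g(x)\geq\tau^{k(x)-1}$.
\item[(b)] $g(x)\leq\hat g(x)$.
\item[(c)] $\eps\, g(x)+\frac tm\sum_b\hat g(xb)=\hat g(x)+t\mu$.
\item[(d)] If $h=2$ then $\hat g(x)\leq\tau+\tau\mu$.
\end{enumerate}
\end{lem}

\begin{proof}
Primes refer to an extension of $x$. A path that gets beyond column $h$
passes through it, so $\alpha'_{i,c}\leq\alpha_{i,c}$ for $c\leq h$.

(a) Take $x'=xb$, and set $u_c=v'_c$ for $c<h$ and $u_h=v'_h+v'_{h+1}$.
Since $\alpha'_{i,h+1}\leq\alpha_{i,h}$, Lemma \ref{compare} applies with
$a=1$. If $b$ does not occur in $x$, then
$\alpha'_{i,h+1}=\alpha_{i,h}-1/m$, and the lemma applies with
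$a=1+v'_{h+1}/m=\tau$.

(b) Take the random extension $x'$. Let $\psi_b$ be the sum of
$\theta'_c(b)v'_c$ over those $c\geq h$ for which
$b\notin\{x'_h,\ldots,x'_c\}$. For $i<h$, equation \eqref{weights} for
$x'$ reads
$$\sum_{i<c<h}\alpha'_{i,c}v'_c+
\frac1m\sum_{b\notin\{x_i,\ldots,x_h\}}\psi_b=1.$$
The variable $\psi_b$ depends on $x$ only through $x_{h-1}$ and $x_h$, so
$\E\psi_b$ is the same for all $m-1$ letters $b\notin\{x_{h-1},x_h\}$. The
equation with $i=h-1$ shows that this common value is $\tau$. Taking
expectations, we see that Lemma \ref{compare} applies with $a=1$,
$u_h=\tau$, and $u_c=\E v'_c$ for $c<h$.

(c) With probability $\eps$ we have $x'=x$, and then
$\tau+v'_1+\cdots+v'_{h-1}=g(x)$. Otherwise $x'$ is the random extension
of $xb$ with $b$ uniform. In that case $v'_h$ has mean $\mu$, so the same
sum has mean $\frac1m\sum_b\hat g(xb)-\mu$.

(d) If $x_2=x_0$, then $\alpha'_{0,c}=\alpha'_{1,c}$ for $c\geq2$, and so
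$v'_1=0$. The other $m-1$ choices of $x_2$ all give the same value of
$\E v'_1$, which must therefore be $\tau\mu$.
\end{proof}

\subsection{The mean cost}

For the rest of this section $x_0x_1\cdots x_h$ is the random word in the
definition of $\mu$, so that $h-1$ is geometric. Put
$$Z=\sum_{b\neq x_1}\theta_1(b).$$
Words with small $Z$ are the walls that make the problem hard. The next
lemma shows that an average bound on failure already makes them rare. Its
proof is at the end of the section.

\begin{lem}\label{moment}
If $\beta\leq1/8$, then $\E Z^{-2}\leq1.44/(m-1/m)^2$.
\end{lem}

\begin{prop}\label{mu}
Suppose $\beta\leq1/8$. Then $\mu\leq0.336$ if $m=5$, and $\mu\leq0.26$ if
$m\geq6$. In all cases $\mu\leq2.7/(m-1/m)$.
\end{prop}

\begin{proof}
Condition on $x_1\cdots x_h$. This fixes $Z$, all the $\theta_c(b)$, and
$v_2,\ldots,v_h$, while $x_0$ is uniform on $m$ letters. Subtracting the
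equations \eqref{weights} for $i=0$ and $i=1$ gives
$$m\alpha_{0,1}v_1=
\sum_{c\geq2:\ x_0\notin\{x_1,\ldots,x_c\}}\theta_c(x_0)v_c .$$
The average of the right side over $x_0$ is
$\sum_{c\geq2}\alpha_{1,c}v_c=1$. Also
$m\alpha_{0,1}=Z-\theta_1(x_0)\geq D$, where $D=Z-\theta_{\max}$ and
$\theta_{\max}=\max_b\theta_1(b)$. Hence $\mu\leq\E D^{-1}$.

Clearly $D\geq Z-1$. A path may begin by stepping up, and the next row
carries the best letter with probability $1/m$. So
$\theta_1(b)\geq\theta_{\max}/m$ for each $b\neq x_1$. This gives
$D\geq\frac45\theta_{\max}$, and hence $D\geq\frac49Z$. The last assertion
now follows from Lemma \ref{moment} and the Cauchy--Schwarz inequality.

For the others we use
$$D^{-1}\leq0.1+3.772\,Z^{-2}.$$
When $Z\geq1.8$, this follows from $D\geq Z-1$ and the identity
$$(Z^2+37.72)(Z-1)-10Z^2=(Z-1.8)(Z-4.6)^2+0.368.$$
When $Z\leq1.8$, it follows from $D\geq\frac49Z$ and $Z^2-22.5Z+37.72>0$.
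Lemma \ref{moment} gives $\mu\leq0.1+5.432/(m-1/m)^2$, which is less than
$0.336$ for $m=5$ and less than $0.26$ for $m\geq6$.
\end{proof}

Basu, Sidoravicius, and Sly \cite{BSS} also control the lower tail of a
crossing probability conditioned on one walk, and they do so scale by
scale. We use instead a self-improvement argument of John--Nirenberg type,
of the kind used for martingale weights (see, for instance, \cite{IK}).

\begin{proof}[Proof of Lemma \ref{moment}]
For $c\geq2$, let $\mathcal G_c$ be generated by the truncated word
$x_0\cdots x_{\min(c,h)}$, and let $Z_c$ be the value of $Z$ for that
word. Then $Z_c$ decreases to $Z$. Also $Z_2\geq m-1/m$, because the
letter $b=x_2$ contributes at least $1-1/m$ and each of the others
contributes $1$.

Suppose $h\geq c$, and consider a cluster counted by $Z_c$. Either it
reaches the top row, and then it counts for every longer word too, or it
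reaches column $c$ and starts afresh as in Remark \ref{lowest}. Lemma
\ref{pair}, the definition of $\beta$, and the lack of memory of geometric
variables give
$$Z_{c+1}\geq\tfrac{23}{24}Z_c,\qquad
\E(Z_c-Z\mid\mathcal G_c)\leq\beta Z_c .$$
Both inequalities are trivial if $h<c$.

Write $Z_{c+1}=(1-\delta_c)Z_c$ and
$\E(Z_c-Z\mid\mathcal G_c)=\zeta_cZ_c$. Then $0\leq\delta_c\leq1/24$,
$0\leq\zeta_c\leq1/8$, and
$\zeta_c=\E(\delta_c+(1-\delta_c)\zeta_{c+1}\mid\mathcal G_c)$. For
$\delta$ and $\zeta$ in these ranges,
$$\frac{1+3.52\,\zeta}{(1-\delta)^2}\leq
1+3.52\big(\delta+(1-\delta)\zeta\big).$$
Indeed, the left side minus the right is nondecreasing in $\zeta$, is
convex in $\delta$, and vanishes at $\delta=0$. So it suffices to check
$\delta=1/24$, $\zeta=1/8$, where the two sides are $1.5679\ldots$ and
$1.5683\ldots$.

It follows that $(1+3.52\,\zeta_c)Z_c^{-2}$ is a supermartingale. Its
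initial value is at most $1.44/(m-1/m)^2$, and monotone convergence
completes the proof.
\end{proof}

\section{Success on complete graphs}\label{sec.success}

For a dead site $z$ with words $x=x(z)$ and $y=y(z)$, put
$$T(z)=g(y)-\frac\tau2,\qquad
J(z)=\max\Big\{0,\ \min\Big\{1,\ \frac12+\frac{g(y)-g(x)}\tau\Big\}\Big\}.$$
Thus $J$ is a smoothed indicator that the horizontal word is the cheaper
one, and transposition turns $J$ into $1-J$. By Lemma \ref{extend}(a), $T$
is positive and is nondecreasing as we go up a vertical gap. Let $T^*(z)$
be its value at the top site of the vertical gap containing $z$.

We bound $[J;V\geq2]$ from below by symmetry, and from above by following
the rightmost live site, as one follows the edge in ordinary oriented
percolation \cite{D}. The \emph{past} of a site $(w,j)$ of the box
consists of $R$, $A$, the letters $S_0,\ldots,S_j$, and the fact that
$B\geq j$.

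\begin{lem}\label{lower}
With $\Delta=[k(x)-2;V=1]$, we have
$$[J;V\geq2]\geq\frac U2+\frac\Delta{2(m-1)}.$$
\end{lem}

\begin{proof}
By transposition, $J$ averages $1/2$ over the sites with $H\geq2$ and
$V\geq2$. If $H=1$, then $g(x)=\tau$, while
$g(y)\geq\tau^{k(y)-1}\geq\tau\big(1+\frac{k(y)-2}{m-1}\big)$. As
$k(y)-2\leq m-1$, this gives $J\geq\frac12+\frac{k(y)-2}{2(m-1)}$.
Finally $[k(y)-2;H=1,V\geq2]=[k(y)-2;H=1]=\Delta$.
\end{proof}

\begin{lem}\label{upper}
$[J;V\geq2]\leq[T^*;V=2]$.
\end{lem}

\begin{proof}
Fix a column $w$. Put $g_c=g(R_c\cdots R_w)$ for $0\leq c<w$, and $g_w=0$.
For $u\geq0$ and $1\leq c\leq w$ let
$$d_c(u)=\min(g_{c-1},u)-\min(g_c,u).$$
Then $d_c(u)$ is nondecreasing in $u$ and lies between $0$ and the weight
$g_{c-1}-g_c$. Also $\sum_cd_c(u)\leq u$.

Let $z=(w,j)$ be dead with $V\geq2$, and let $r=w-H(z)$, so that $(r,j)$
is live. For $r<c\leq w$, say that $z$ \emph{clears} $c$ if either
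\begin{itemize}
\item $B=j$; or
\item $B>j$, $S_{j+1}\notin\{R_r,\ldots,R_c\}$, and an open path leads
from $(c,j+1)$ to column $w$ or row $B$.
\end{itemize}
Given the past of $z$, this has probability
$\eps+t\alpha_{0,c-r}\geq\alpha_{0,c-r}$, where $\alpha$ refers to the
word $x(z)$. The numbers $d_c(T(z))$ with $r<c\leq w$ fall short of the
weights of $x(z)$ by a total of $(g(x(z))-T(z))_+$. So \eqref{weights} and
$\alpha_{0,c-r}\leq1/\tau$ give
$$\E\Big(\sum_{c:\ z\text{ clears }c}d_c(T(z))\ \Big|\ \text{past}\Big)
\geq\max\Big\{0,\ 1-\frac{(g(x(z))-T(z))_+}\tau\Big\}=J(z).$$

Now observe that \emph{each $c$ is cleared at most once in a vertical
gap}. Suppose $z$ clears $c$, and $z'=(w,j')$ is a higher site of the same
gap. The open path from $(c,j+1)$ consists of live sites, so it cannot
meet column $w$ in rows $j+1,\ldots,j'$. It therefore has a site in row
$j'$ and in one of the columns $c,\ldots,w-1$. Thus $w-H(z')\geq c$, and
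$z'$ cannot clear $c$.

So the sum of $d_c(T(z))$ over all clearings in one vertical gap is at
most $\sum_cd_c(T^*)\leq T^*$. Each gap that contributes has exactly one
site with $V=2$. Summing over gaps and taking expectations proves the
lemma.
\end{proof}

It remains to bound $T^*$. By Lemma \ref{extend}(c) it grows by about
$\mu$ per row, but the initial term also matters. We reduce that term by
crediting each site with savings still to come. A gap that continues uses
up the allowance in \eqref{budget}, and a gap that ends on a new letter
never pays for that letter.

\begin{dfn}\label{credit}
Let $z=(w,j)$ be dead with $V\geq2$. (This forces $w\geq2$, since in
column $1$ only closed sites are dead.) If $m\geq6$, put $\lambda=1/2$ and
$s(z)=\lambda e(y(z))$. If $m=5$, put $\lambda=5/8$, let $\kappa$ be the
number of distinct letters among $R_{w-1}$ and the letters of $y(z)$, and
put $s(z)=\sigma_\kappa$, where
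$$\sigma_2=\sigma_3=0.76,\qquad\sigma_4=0.39,\qquad
\sigma_5=0.155,\qquad\sigma_6=0.$$
As the one exception, put $s(z)=0.5$ when $m=5$, $\kappa=4$ and $V=2$.
In all cases let
$$\Phi(z)=\hat g(y(z))-\frac\tau2-s(z),\qquad \nu=t\mu+0.135\,\eps.$$
\end{dfn}

\begin{lem}\label{growth}
$[T^*;V=2]\leq[\Phi;V=2]+\nu U+\lambda tP/m$.
\end{lem}

\begin{proof}
Let $z=(w,j)$ be dead with $V\geq2$, write $y=y(z)$, and condition on the
past of $z$. If $B>j$, the letter $b=S_{j+1}$ determines whether
$z'=(w,j+1)$ is dead. Put $L(b)=s(z')$ if it is, and
$L(b)=\hat g(yb)-g(y)$ if it is not. By Lemma \ref{extend}(a,b),
$L(b)\geq0$. We claim that
\begin{equation}\label{claim}
s(z)\leq\lambda e(y)+\frac1m\sum_{b\neq S_j}L(b).
\end{equation}

This is trivial for $m\geq6$, so let $m=5$. One letter is sure to make
$z'$ dead without changing $\kappa$. If $S_j\neq R_w$, it is $b=R_w$,
which closes $z'$. If $S_j=R_w$, it is $b=R_{w-1}$, since then the lower
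and left neighbors of $z'$ are both closed. This letter has
$L(b)=\sigma_\kappa$. Each of the $6-\kappa$ letters not counted by
$\kappa$ has $L(b)\geq\min\{\sigma_{\kappa+1},g(y)/4\}$, by Lemma
\ref{extend}(a,b). Here $g(y)/4\geq5/16$ always, and
$g(y)/4\geq25/64>0.39$ if $k(y)\geq3$. Since
$e(y)=(6-k(y))/5$ and $k(y)\leq\kappa$, the right side of \eqref{claim} is
at least
$$
\begin{array}{ll}
0.125+0.155/5=0.156 & \text{if }\kappa=5,\\[2pt]
0.25+(0.39+2\cdot0.155)/5=0.39 & \text{if }\kappa=4,\\[2pt]
0.375+(0.39+2\cdot0.155)/5=0.515\quad & \text{if }\kappa=4,\ V=2,\\[2pt]
0.375+(0.76+3\cdot0.39)/5=0.761 & \text{if }\kappa=3,\ k(y)=3,\\[2pt]
0.5+(0.76+3\cdot5/16)/5>0.83 & \text{if }\kappa\leq3,\ k(y)=2.
\end{array}
$$
The case $\kappa=6$ is trivial, so \eqref{claim} is proved. We also have
$s(z)\leq\lambda+0.135$ for every $m$. Averaging the two bounds gives
$$s(z)\leq\lambda(\eps+t\,e(y))+0.135\,\eps+\frac tm\sum_bL(b).$$

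Let $\Phi^+(z)=\Phi(z')$ if the gap continues above $z$, and
$\Phi^+(z)=T(z)$ if it ends at $z$. By Lemma \ref{extend}(c),
\begin{align*}
\E(\Phi^+(z)\mid\text{past})
&=\eps\, g(y)+\frac tm\sum_b\big(\hat g(yb)-L(b)\big)-\frac\tau2\\
&\leq\Phi(z)+\nu+\lambda(\eps+t\,e(y)).
\end{align*}
Summed over the sites of a gap with $V\geq2$, the differences
$\Phi^+-\Phi$ telescope to the value of $T^*-\Phi$ at the site with $V=2$.
All the expectations converge absolutely, because the weights are bounded
by $\tau/\eps$. Hence
$$[T^*-\Phi;V=2]\leq\nu U+\lambda\,[\eps+t\,e(y);V\geq2],$$
and \eqref{budget} finishes the proof.
\end{proof}

\begin{prop}\label{key}
If $\beta\leq1/8$, then
\begin{equation}\label{keyineq}
(1-2\nu)(m+t)\,\eta\leq\rho\,t(1-t\eta),
\end{equation}
where $\rho=0.364$ for $m=5$, and $\rho=(\tau+2\tau\mu+2/m)/m\leq0.36$ for
$m\geq6$.
\end{prop}

\begin{proof}
Every site with $V=2$ lies just above a dead site $z=(w,j)$ with $V=1$.
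The site above such a $z$ is live if $S_{j+1}$ does not occur in $x(z)$.
So it can be dead only if $S_{j+1}=R_{w-1}$, or if $S_{j+1}$ is one of the
$k(x(z))-2$ letters of $x(z)$ other than $R_{w-1}$ and $R_w=S_j$. These
two kinds of site contribute at most $tP/m$ and $\Delta/m$, respectively,
to $[V=2]$.

By Lemma \ref{extend}(d), $\Phi\leq\tau/2+\tau\mu-s$ when $V=2$. At such
sites $s\geq0.5$ if $m=5$, and $s\geq(m-2)/(2m)\geq1/3$ if $m\geq6$. In
both cases $s\geq\tau\mu$ by Proposition \ref{mu}, and so
$\Phi\leq\tau/2$. We use this bound for sites of the second kind. Sites of
the first kind have $\kappa\leq3$ when $m=5$, so they satisfy
$\Phi\leq\phi$, where $\phi$ is the positive number
$$\phi=\begin{cases}
0.625+0.42-0.76=0.285&\text{if }m=5,\\
\tau/2+\tau\mu-1/2+1/m&\text{if }m\geq6.
\end{cases}$$
Lemmas \ref{lower}, \ref{upper} and \ref{growth} now give
$$\frac U2+\frac\Delta{2(m-1)}\leq
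\frac{(\phi+\lambda)tP}m+\frac{\tau\Delta}{2m}+\nu U.$$
The terms in $\Delta$ cancel, and $2(\phi+\lambda)/m=\rho$. Substituting
\eqref{PU} gives \eqref{keyineq}.
\end{proof}

The last step is a continuity bootstrap, as used for example in the lace
expansion \cite{S}.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\beta=1/8$ for some $t$. Then $\eps\leq1/16$ by Lemma
\ref{pair}, and \eqref{keyineq} holds.

If $m\geq6$, then $\nu\leq0.26$, and $\eta\geq t^2/8$ by \eqref{eta}. The
left side of \eqref{keyineq} is then at least
$0.48\cdot6.9\cdot\frac{15}{128}\,t>0.38\,t$, while the right side is at
most $0.36\,t$.

If $m=5$, then $1-2\nu\geq0.328+0.4\,\eps$, and \eqref{eta} gives
$$\eta=0.1\,t+0.06\,t^2\geq0.16-0.22\,\eps.$$
The left side of \eqref{keyineq} is at least
$$(0.328+0.4\,\eps)(0.96-1.48\,\eps)\geq0.314-0.14\,\eps,$$
while the right side is at most
$$0.364\,(1-\eps)(0.84+0.38\,\eps)\leq0.306-0.16\,\eps.$$

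Both cases are contradictory, so $\beta$ never equals $1/8$. It is
continuous in $t$, and it tends to $0$ as $t\to0$ by Lemma \ref{pair}.
Hence $\beta<1/8$ for all $t\in(0,1)$. Letting $t\to1$ in \eqref{eta}, we
get
$$\frac1{m^2}\leq q_n\leq\frac18+\frac7{8m^2}\leq0.16.$$
Finally, \eqref{keyineq} now holds for all $t$, with $\mu=O(1/m)$
uniformly in $t$ by Proposition \ref{mu}. Letting $t\to1$ there gives
$q_n\leq(1+O(1/n))/n^2$, which matches the lower bound $1/m^2$.
\end{proof}

\begin{rem}
The argument needs $\mu<1/2$. The proof of Proposition \ref{mu} shows that
$\mu\geq1/(m-1)$, so $K_4$ would require a better comparison than Lemma
\ref{upper}. For $K_5$ this obstruction is absent, but our treatment of
short gaps loses too much.
\end{rem}

\section{Variants}\label{sec.variants}

\subsection{Evasive walks}

The constructions in \cite{ALLPZ} give null sets of evasive walks. On six
or more vertices, it is the walks that are not evasive which form a null
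set.

\begin{prop}
For $n\geq6$, almost every walk on $K_n$ is evasive.
\end{prop}

\begin{proof}
The evasive walks have positive measure, by Theorem \ref{main} and
Fubini's theorem. Suppose that $R_2R_3\cdots$ is evasive. Then for some
letter $b\neq R_2$, it forms a successful pair with positive probability
with a random walk started at $b$. Choose $a\notin\{R_1,R_2,b\}$. If $S$
begins with $ab$, the demon can move the first token from $R_1$ to $R_2$,
and then the second from $a$ to $b$. So $R_1R_2\cdots$ is evasive. The set
of evasive walks thus contains its preimage under the shift. The shift is
ergodic, so this set has measure one.
\end{proof}

\subsection{Other graphs}

Let $G$ be a finite connected graph, possibly with loops. Say that $G$
\emph{projects to $K_n$} if its vertices can be divided into $n$ classes
so that each vertex has the same positive number of neighbors in every
class other than its own.

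\begin{prop}
If $G$ projects to $K_n$ for some $n\geq6$, then the clairvoyant demon
succeeds on $G$.
\end{prop}

\begin{proof}
Record the classes visited by a random walk on $G$, and delete consecutive
repetitions. The result is a random walk on $K_n$. With positive
probability the two projected walks form a successful pair. The demon then
follows their schedule, replacing each move by all the steps that take the
token into its next class. The tokens are always in different classes.
\end{proof}

The complete graph with a loop at every vertex projects to $K_n$. So two
independent sequences of independent uniform letters can be scheduled with
positive probability over any alphabet of at least six letters; this is
the form of the problem in \cite{Gr,BSS}. The icosahedron projects to
$K_6$, with the antipodal pairs as classes. For $d\geq7$ the cube
$\{0,1\}^d$ projects to $K_8$, by the linear map to $\mathbb F_2^3$ that
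sends seven basis vectors to the seven nonzero vectors and the rest to
zero. The demon therefore succeeds on all of these graphs.

\end{document}
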